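\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathcal{I}}
\title[Arithmetic homogeneous algorithms]{Arithmeticity of homogeneous multidimensional continued fraction algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The Euclidean algorithm cuts the positive quadrant into two unimodular copies of itself. A homogeneous continued fraction algorithm of Markov type does the same with finitely many rational cones in $\R^d$. Its closed paths generate a subgroup of $GL(d,\Z)$, which for Rauzy induction is the Rauzy--Veech group. We prove that if this group is strongly irreducible, then it is commensurable with $SL(d,\Z)$ or with an integral symplectic group. No convergence, ergodicity or geometric model is assumed.
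\end{abstract}

\maketitle

\section{Introduction}

This paper is about the groups generated by homogeneous continued fraction algorithms. There are two reasons to study them.

The first comes from ergodic theory. Veech \cite{veech} proved that non-normalized Rauzy induction is ergodic. Chaika and Nogueira \cite{cn} extended this to a class of algorithms on directed graphs for which Teichm\"uller theory is not available. Such an algorithm moves vectors by integer matrices, and one wants to know which group is acting. For Rauzy induction, Zorich \cite{zor} conjectured that the group is Zariski dense in the symplectic group. Avila and Viana \cite{av} proved the weaker property needed for simplicity of the Lyapunov spectrum. Avila, Matheus and Yoccoz \cite{amy} in the hyperelliptic case, and Guti\'errez-Romo \cite{gr} in general, showed that the group has finite index in $Sp(2g,\Z)$. Quadratic differentials are treated in \cite{bdggs}. These proofs use surfaces or explicit generators. Particular continued fraction algorithms have been studied by computation \cite{fs}, but we know of no general result.

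The second comes from thin groups, that is, subgroups of $GL(d,\Z)$ having infinite index in the integer points of their Zariski closure \cite{sar}. The branches of an algorithm map cones onto subcones with disjoint interiors. This is a ping-pong configuration, and ping-pong is the usual source of thin groups. We show that an irreducible configuration cannot be thin when the subcones leave no gap.

Markov algorithms and their monodromy groups are defined in Section 2. They include the Rauzy induction type algorithms of \cite{cn} and the simplicial systems of \cite{fou}. A subgroup of $GL(d,\Z)$ is \emph{strongly irreducible} if no subgroup of finite index preserves a subspace of $\Q^d$ other than $0$ and $\Q^d$. The main theorem is the following.

\begin{thm}\label{main}
Let $\Gamma\subset GL(d,\Z)$ be the monodromy group of a connected nontrivial Markov algorithm. If $\Gamma$ is strongly irreducible, then one of the following holds.
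\begin{enumerate}
\item $\Gamma$ has finite index in $GL(d,\Z)$.
\item $\Gamma$ preserves, up to sign, a nondegenerate integral symplectic form $\Omega$, and is commensurable with $Sp(\Omega,\Z)$.
\end{enumerate}
\end{thm}

Thus the strong form of Zorich's conjecture is a consequence of the tiling property of an algorithm. The hypothesis can be checked on a single closed path (Section 6). The first half of the proof does not need it.

\begin{thm}\label{trans}
The monodromy group of every connected nontrivial Markov algorithm contains a transvection.
\end{thm}

A transvection alone does not rule out thinness \cite{bt}, so the tiling has to be used a second time. For algorithms without memory, Theorem \ref{main} reads as follows.

\begin{cor}\label{tiling}
Let $M_1,\dots,M_k\in GL(d,\Z)$, $k\geq2$, be such that the cones $M_i\R^d_+$ have disjoint interiors and union $\R^d_+$. If the group they generate is strongly irreducible, then it is arithmetic. If moreover $d$ is odd, it has finite index in $GL(d,\Z)$.
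\end{cor}

The theory of arithmetic groups now applies to all these algorithms, including those which are not ergodic.

\begin{cor}\label{cons}
Let $\Gamma$ be as in Theorem \ref{main}, with $d\geq3$. Then $\Gamma$ contains a principal congruence subgroup of $SL(d,\Z)$ or of $Sp(\Omega,\Z)$. It acts ergodically on $\R^d$, and every vector which is not a multiple of a rational vector has a dense $\Gamma$-orbit.
\end{cor}

The proof follows the algorithm along the faces of its cones. Degenerations of this kind appear, for other purposes, in the work of Kerckhoff \cite{ker} and Fougeron \cite{fou}. We use them to find three transvections in a special position, which we call a fork. The passage from a fork to arithmeticity is due to Venkataramana \cite{ven} and to Singh and Venkataramana \cite{sv}.

Section 2 defines the algorithms and a procedure for lowering their dimension. Section 3 describes groups without forks. Theorem \ref{trans} is proved in Section 4, and Theorem \ref{main} and its corollaries in Section 5. Section 6 gives examples and states the limits of the result.

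\section{Homogeneous Markov algorithms}

\subsection{Definitions}
A convex cone is \emph{pointed} if it contains no line. Unless otherwise stated, a \emph{cone} is a pointed rational polyhedral cone with nonempty interior. Its \emph{vertices} are the primitive integer vectors on its extreme rays.

\begin{defn}
A \emph{Markov algorithm} $\I$ in dimension $d$ consists of a finite directed graph, a cone $C_\pi\subset\R^d$ for each node $\pi$, and a matrix $M_e\in GL(d,\Z)$ for each arrow $e$, such that for every $\pi$
$$
C_\pi=\bigcup_{e:\pi\to\pi'}M_eC_{\pi'},
$$
the cones on the right having disjoint interiors. Loops and multiple arrows are allowed. The algorithm is \emph{connected} if every node can be reached from every other. It is \emph{nontrivial} if some node has at least two outgoing arrows.
\end{defn}

The associated map sends $(x,\pi)$ to $(M_e^{-1}x,\pi')$ when $x\in M_eC_{\pi'}$. For a path $\gamma=e_1\cdots e_k$ from $\pi$ to $\pi'$, put $M_\gamma=M_{e_1}\cdots M_{e_k}$. The cone $K_\gamma=M_\gamma C_{\pi'}$ is a \emph{cylinder} of level $k$. The cylinders of a given level tile $C_\pi$. The \emph{children} of $K_\gamma$ are the cylinders $K_{\gamma e}$.

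Suppose that $\I$ is connected. The matrices of the closed paths at $\pi$ form a semigroup, and the group $\Gamma_\pi$ which it generates is the \emph{monodromy group}. Let $\gamma$ go from $\pi$ to $\pi'$, let $\delta$ go back, and let $\beta$ be closed at $\pi'$. The identity $M_\gamma M_\beta M_\gamma^{-1}=M_{\gamma\beta\delta}M_{\gamma\delta}^{-1}$ and its symmetric version give $M_\gamma\Gamma_{\pi'}M_\gamma^{-1}=\Gamma_\pi$. So the base node plays no role. The group is finitely generated, being a quotient of the fundamental group of the graph.

If a connected algorithm is trivial, its graph is a single cycle whose matrix permutes the vertices of a cone, so its monodromy is finite. If it is nontrivial, every nonempty closed path $\beta$ meets a node with two outgoing arrows. Then $M_\beta$ maps a cone strictly into itself and has infinite order.

\begin{lem}\label{basic}
\begin{enumerate}
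\item[(a)] Given cones $K,K'$, there is $\kappa>0$ such that $|Mx|\geq\kappa|x|$ whenever $x\in K'$, $M\in GL(d,\Z)$ and $MK'\subset K$.
\item[(b)] In any Markov algorithm, let $\gamma_1,\gamma_2,\dots$ be paths from $\pi$, each a proper initial part of the next. Suppose that a rational vector $x$ lies in every $K_{\gamma_k}$. Then there are $k<l$ such that $\gamma_l=\gamma_k\beta$ with $\beta$ closed, and
$g=M_{\gamma_k}M_\beta M_{\gamma_k}^{-1}$ fixes $x$. Moreover $gK_{\gamma_k}=K_{\gamma_l}$.
\item[(c)] Let $K$ be a closed convex cone and $N$ a nilpotent matrix with $e^NK\subset K$. If $x\in K$ and $N^2x=0$, then $Nx\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $w$ be an integral linear form which is positive on $K\setminus\{0\}$. Write $x=\sum\lambda_ib_i$, where $\lambda_i\geq0$ and the $b_i$ are the vertices of $K'$. Then $w(Mx)\geq\sum\lambda_i\geq|x|/\max|b_i|$.

(b) We may take $x$ integral. By (a) the integer vectors $M_{\gamma_k}^{-1}x$ are bounded. So two of the paths give the same vector and end at the same node.

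(c) The vectors $k^{-1}e^{kN}x=k^{-1}x+Nx$ lie in $K$ for all $k\geq1$.
\end{proof}

We call an element $g$ as in (b) a \emph{return}. In a connected nontrivial algorithm, returns belong to $\Gamma_\pi$ and have infinite order.

\subsection{Links}
Let $d\geq2$. The \emph{link} of $\I$ is the following Markov algorithm in dimension $d-1$. Its nodes are the pairs $(\pi,b)$, where $b$ is a vertex of $C_\pi$. The cone of $(\pi,b)$ is the image of $C_\pi$ in $\R^d/\R b$, with the lattice $\Z^d/\Z b$. An arrow $e:\pi\to\pi'$ with $M_eb'=b$ gives an arrow $(\pi,b)\to(\pi',b')$, which carries the map induced by $M_e$. The tiling condition holds because $C_\pi$ is covered near $b$ by the cones $M_eC_{\pi'}$ containing $b$, and each of them has $b$ as a vertex.

The construction can be iterated. A node of the $j$-th link is a node $\pi$ together with a chain of faces $F_1\subset\dots\subset F_j$ of $C_\pi$, where $\dim F_i=i$.

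The link need not be connected. However, from each node one can reach a \emph{terminal component}, that is, a strongly connected set of nodes which no arrow leaves. A terminal component $\mathcal T$ is itself a connected Markov algorithm.

Fix a node $(\pi,b)$ of $\mathcal T$. Let $\Gamma(\mathcal T)\subset\Gamma_\pi$ be generated by the $d\times d$ matrices of the closed paths of $\mathcal T$ at that node. This group fixes $b$ and maps onto the monodromy group of $\mathcal T$. We call $\mathcal T$ \emph{faithful} if this map is injective, a condition which does not depend on the node. If $\mathcal T$ is not faithful, then $\Gamma(\mathcal T)$ contains an element $x\mapsto x+\xi(x)b$ with $\xi\neq0$.

\begin{defn}
A connected nontrivial algorithm is \emph{reduced} if no terminal component of its link is faithful.
\end{defn}

\begin{lem}\label{reduce}
Let $\I$ be connected and nontrivial. There are a node $\pi$, an integer $0\leq j\leq d-2$ and faces $0=F_0\subset F_1\subset\dots\subset F_j$ of $C_\pi$, spanning subspaces $V_i$ of dimension $i$, with the following property. Put $V=V_j$. There is a reduced algorithm $\I'$ on $\R^d/V$, whose base cone is the image of $C_\pi$, such that:
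\begin{enumerate}
\item[(a)] Each path of $\I'$ from its base node determines a path of $\I$ from $\pi$. The cylinder $\tilde K$ of the latter projects onto the cylinder $K$ of the former, and $\tilde K$ meets $F_i\setminus F_{i-1}$ for $1\leq i\leq j$.
\item[(b)] The closed paths of $\I'$ generate a subgroup $\tilde\Lambda\subset\Gamma_\pi$ which acts trivially on each $V_i/V_{i-1}$. It maps isomorphically onto the monodromy group $\Lambda$ of $\I'$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\I$ is not reduced, replace it by a faithful terminal component of its link, and repeat. A faithful component has infinite monodromy, so it is nontrivial. Every algorithm in dimension one is trivial, so the process stops in dimension at least two.

The result is a terminal component of the $j$-th link. The matrix of one of its paths maps the chain of faces at the final node into the chain at the initial node. This gives (a). Statement (b) follows by composing the isomorphisms of the successive steps.
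\end{proof}

\section{Transvections and forks}

A \emph{transvection} is an integer matrix $t=1+c\otimes\xi$, acting by $x\mapsto x+\xi(x)c$, where $c\neq0$, $\xi\neq0$ and $\xi(c)=0$. One may take $c$ and $\xi$ integral. Any nonzero multiple of $c$ is a \emph{center} of $t$, and any nonzero multiple of $\xi$ is an \emph{axis}.

Let $t'=1+c'\otimes\xi'$ be another transvection. We say that $t$ and $t'$ are
\begin{itemize}
\item \emph{parallel} if they have the same centers and the same axes;
\item \emph{orthogonal} if $\xi(c')=\xi'(c)=0$, in which case they commute;
\item \emph{partners} if $\xi(c')\xi'(c)\neq0$.
\end{itemize}

\begin{defn}
A \emph{fork} is a triple of transvections $(t,t_1,t_2)$ such that $t_1$ and $t_2$ are orthogonal and not parallel, and both are partners of $t$.
\end{defn}

A transvection of a group $\Lambda$ is \emph{active} if it has a partner in $\Lambda$. The \emph{classes} of $\Lambda$ are the connected components of the partner relation on the active transvections. They are permuted by conjugation.

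\begin{lem}\label{nofork}
Suppose that $\Lambda\subset GL(d,\Z)$ contains no fork, and let $t=1+c\otimes\xi\in\Lambda$ be active.
\begin{enumerate}
\item[(a)] A transvection of $\Lambda$ sharing a center or an axis with $t$ is parallel to $t$. Every transvection of $\Lambda$ is a partner of $t$ or is orthogonal to $t$.
\item[(b)] Two members of a class are parallel or are partners. Members of different classes are orthogonal. There are at most $d/2$ classes.
\item[(c)] Let $Q$ be the span of the centers of the class of $t$. If $g\in\Lambda$ preserves the line of $c$ or the line of $\xi$, then some positive power of $g$ agrees on $Q$ with a power $t^k$, $k\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $s$ be a partner of $t$. If $t'$ shares a center or an axis with $t$ and is not parallel to it, then $(s,t,t^kt')$ is a fork for large $k$.

Now let $t'=1+c'\otimes\xi'$ with $\xi(c')\neq0=\xi'(c)$. Then $t'tt'^{-1}$ has center $c$ and axis $\xi-\xi(c')\xi'$. So $\xi'$ is proportional to $\xi$, contradicting $\xi'(c')=0$. The case $\xi(c')=0\neq\xi'(c)$ is dual.

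(b) Two transvections with a common partner are partners or orthogonal, by (a). In the second case they are parallel, since there is no fork. The first assertion follows by induction along a chain of partners, and the second follows from (a). Choose a pair of partners in each class. The matrix of values of their axes on their centers is block diagonal and invertible, which gives the bound.

(c) By (a) applied to $gtg^{-1}$, the element $g$ preserves both lines. So $g^2$ fixes $c$ and $\xi$. Let $s=1+c'\otimes\xi'$ be a partner of $t$, with all data integral, and put $n=\xi(c')\xi'(c)$. After passing to a power, $g$ fixes $c$ and $\xi$, and $g\equiv1\pmod n$. Then
$$
\xi'(t^kgc')=\xi'(gc')+kn
$$
vanishes for some integer $k$. Put $h=t^kg$. The transvection $hsh^{-1}$ is a partner of $t$ but not of $s$, so it is parallel to $s$. Since $h$ fixes $c$ and $\xi$, it follows that $h$ fixes $c'$ and $\xi'$.

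Let $c''$ be a center of another partner of $t$. The same argument, applied to $h$, gives $t^lh^pc''=c''$ for some $l$ and some $p\geq1$. Applying $\xi'$, which is fixed by $h$, we get $l=0$. By (b), $Q$ is spanned by $c$ and finitely many such centers. So a positive power of $h$ is the identity on $Q$. As $g$ commutes with $t$, this proves (c).
\end{proof}

\section{Proof of Theorem \ref{trans}}

Throughout this section we use the notation of Lemma \ref{reduce}. We identify $\R^d/V$ with $\R^m$, and write $C$ for the base cone of $\I'$ and $S\subset\Lambda$ for the semigroup of its closed paths. The lift of $g\in\Lambda$ to $\tilde\Lambda$ is denoted by $\tilde g$.

Theorem \ref{trans} follows at once from three propositions.

\begin{prop}\label{product}
Suppose that $\Lambda$ contains no fork. Let $Q_1,\dots,Q_r$ be the spans of the centers of its classes. Then each $Q_a$ is a plane, $\R^m=Q_1\oplus\dots\oplus Q_r$, and every cylinder $K$ of $\I'$ is the sum of the cones $K\cap Q_a$. Each $C\cap Q_a$ has a center of class $a$ in its relative interior.
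\end{prop}

In other words, a reduced algorithm without a fork behaves like a product of Euclidean algorithms.

\begin{prop}\label{lift}
Suppose that $\Lambda$ contains no fork. For each $a$, let $t_a$ be a transvection of class $a$ with a center in the relative interior of $C\cap Q_a$. Then at least one $\tilde t_a$ is a transvection which fixes $V$ pointwise.
\end{prop}

\begin{prop}\label{rigid}
Suppose that $\Lambda$ contains a fork. Then $\tilde\Lambda$ contains a transvection $\tau$ and a unipotent element $u$ such that $u$ fixes a center of $\tau$ and $\log u$ is not a multiple of $\tau-1$.
\end{prop}

\subsection{Proof of Proposition \ref{product}}
In this subsection all cylinders are cylinders of $\I'$ contained in $C$.

\smallskip
\emph{Step 1: every vertex is a center.}
Let $b$ be a vertex of a cylinder $K$. Continue the path of $K$ in the link until it reaches a terminal component. This component is not faithful. So there are a cylinder $K'\subset K$ with vertex $b$ and a semigroup $\Sigma\subset\Lambda$ with the following properties. The elements of $\Sigma$ fix $b$ and map $K'$ onto cylinders contained in $K'$. The group generated by $\Sigma$ contains a transvection with center $b$.

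\smallskip
\emph{Step 2: every transvection of $\Lambda$ is active.}
Let $Q=\sum Q_a$. By Lemma \ref{nofork}(a), the axis of an inactive transvection vanishes on $Q$. So it suffices to show that $Q=\R^m$.

Suppose not. A transvection with center outside $Q$ is inactive. Its axis is therefore nonzero at some vertex of $C$ outside $Q$, and this vertex is again a center. Hence there is a cyclic sequence of transvections $t_i=1+c_i\otimes\xi_i$ of $\Lambda$ with $c_i\notin Q$ and $\xi_i(c_{i+1})\neq0$. Take a shortest one. No two of its members are partners, so its length is at least three and $\xi_3(c_2)=0$. Then
$$
t_2t_3t_2^{-1}t_3^{-1}=1+\xi_2(c_3)\,c_2\otimes\xi_3
$$
can replace the pair $t_2,t_3$, which shortens the sequence. This is a contradiction.

Each vertex of a cylinder now has a \emph{type} $a$, namely the class of the transvections centered at it. An axis of class $a$ vanishes on the vertices of the other types. Hence every cylinder has vertices of every type.

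\smallskip
\emph{Step 3: the vertices of one type span a face.}
In Step 1 let $b$ have type $a$, and let $t=1+b\otimes\xi$ belong to the group generated by $\Sigma$. If every element of $\Sigma$ had finite order on $Q_a$, the image of $\Sigma$ in $GL(Q_a)$ would be a torsion group. It would then contain $t|_{Q_a}$, which has infinite order. So Lemma \ref{nofork}(c) gives
\begin{equation}\label{twist}
g\in\Sigma\quad\text{with}\quad g|_{Q_a}=t^k|_{Q_a},\quad k\neq0.
\end{equation}

Let $x\neq b$ be a vertex of $K'$ of type $a$. Lemma \ref{basic}(c), applied in $K'\cap Q_a$, gives $k\xi(x)\geq0$, and Lemma \ref{nofork}(b) gives $\xi(x)\neq0$. Add to $k\xi$ a small multiple of the axis of a partner of $t$. We obtain a combination $\varphi$ of axes of class $a$ which is positive on all vertices of $K'$ of type $a$.

The same holds for every cylinder contained in $K'$. Indeed, a point of $K'\cap\ker\varphi$ is a combination of vertices of other types. It is killed by all axes of class $a$, so it is not a center of class $a$.

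Do this for $a=1,\dots,r$ in turn, and pass to a smaller cylinder of the form $hC$ with $h\in S$. Pulling back by $h$, which permutes the classes, we get forms $\varphi_1,\dots,\varphi_r$ for $C$ itself. Each $\varphi_a$ vanishes on the $Q_{a'}$ with $a'\neq a$, and is positive on the vertices of type $a$ of every cylinder. Therefore
$$
E_a(K):=K\cap Q_a=K\cap\bigcap_{a'\neq a}\ker\varphi_{a'}
$$
is the face of $K$ spanned by its vertices of type $a$.

\smallskip
\emph{Step 4: $E_a(K)$ spans $Q_a$.}
Let $W_a$ be the span of $E_a(C)$. An element $h\in S$ permutes the faces by type:
$$
hE_a(C)=E_{h(a)}(hC)\subset E_{h(a)}(C).
$$
Summing dimensions over $a$ gives $hW_a=W_{h(a)}$, and this extends to all $h\in\Lambda$. Every cylinder $K$ contains some $hC$, so $E_a(K)$ also spans $W_a$.

The transvections of class $a$ preserve $W_a$, and $W_a$ contains a vertex of type $a$. Applying the partners of a transvection centered at that vertex, we find all centers of class $a$ in $W_a$. So $W_a=Q_a$.

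\smallskip
\emph{Step 5: an axis which changes sign.}
We claim that some transvection of class $a$ has a center in $E_a(C)$ and an axis taking both signs on $E_a(C)$. For an axis of class $a$, this is the same as taking both signs on $C$.

Let $b$ be a vertex of $C$ of type $a$, and let $\xi$ be a corresponding integral axis. Suppose that $\xi\geq0$ on $C$, and that no form $\xi h^{-1}$, $h\in S$, changes sign on $C$. Since $\xi h^{-1}\geq0$ on $hC$, all these forms lie in the dual cone of $C$. They are bounded, by Lemma \ref{basic}(a) applied to the dual cone and the identity $(\xi h^{-1})h=\xi$. So they form a finite $\Lambda$-invariant set. This is impossible, because $\xi$ has an infinite orbit under a partner.

Thus $\xi h^{-1}$ takes both signs on $C$ for some $h\in S\cup\{1\}$. For $n\geq1$, the form $\xi h^{-n}$ then takes both signs on $h^{n-1}C\subset C$. Choose $n$ so that $h^n$ preserves each class. The center $h^nb$ proves the claim.

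\smallskip
\emph{Step 6: $\dim Q_a=2$.}
Two partners have independent centers, so $\dim Q_a\geq2$. Suppose that $\dim Q_a\geq3$, and write $E=E_a$. Let $t=1+b\otimes\xi$ be given by Step 5, with $b\in E(C)$. Call a cylinder $K$ \emph{good} if $b\in E(K)$ and $\xi$ takes both signs on $E(K)$. Thus $C$ is good.

Let $K$ be good, and suppose that a child $K''$ has $E(K'')\neq E(K)$. We show that some good child has the same property. Let $p$ be the projection modulo $Q_a$. Choose $y$ with $p(y)$ in the interior of $p(K'')$ and on the boundary of no $p(K')$, where $K'$ ranges over the children of $K$. Take a generic $x\in E(K)$ and a small $\delta>0$. By Steps 3 and 4, $x+\delta y$ lies in $K$. It lies in a child $K'$ exactly when $x\in E(K')$ and $p(y)\in p(K')$, and it is then interior to $K'$. Consequently the faces $E(K')$ with $p(y)\in p(K')$ tile $E(K)$. Since $E(K'')$ is one of them, all of them are proper subsets of $E(K)$.

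The cone $E(K)\cap\ker\xi$ contains $b$ and has dimension at least two. So one of these tiles $E(K')$ contains $b$ and a point $z\in\ker\xi$ not proportional to $b$. By Lemma \ref{nofork}(b), $\xi$ is nonzero at every vertex of $E(K')$ not proportional to $b$. Writing $z$ as a nonnegative combination of vertices, we see that $\xi$ takes both signs on $E(K')$. Thus $K'$ is good.

By (\ref{twist}), the face $E$ is not constant on the cylinders contained in any given cylinder. Start from a good cylinder and follow a shortest continuation along which $E$ changes. The cylinders before the change are good, and the last arrow can be replaced by one leading to a good child, as above. In this way we get nested good cylinders whose faces $E$ decrease strictly.

Lemma \ref{basic}(b) now gives $g\in\Lambda$ and a good $K$ with $gb=b$ and $gE(K)\subsetneq E(K)$. By Lemma \ref{nofork}(c), $t^kE(K)\subset E(K)$ for some $k\neq0$. Since $\xi$ takes both signs on $E(K)$, Lemma \ref{basic}(c) puts both $b$ and $-b$ in $E(K)$. This is a contradiction.

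\smallskip
The axes of two partners of class $a$ are independent on the plane $Q_a$ and vanish on the other planes. So the sum of the $Q_a$ is direct. A cylinder is spanned by its vertices, hence is the sum of its faces $E_a$. Finally, the center found in Step 5 is interior to $E_a(C)$. \qed

\subsection{Proof of Proposition \ref{lift}}
Write $t_a=1+c_a\otimes\xi_a$, with $c_a$ interior to $C\cap Q_a$. The lifts $\tilde t_a$ are unipotent and commute. Put $N_a=\log\tilde t_a$. Choose $v_i\in F_i\setminus F_{i-1}$ and a lift $\tilde c_a$ of $c_a$.

In the list $v_1,\dots,v_j,\tilde c_a$, let $i(a)$ be the position of the first vector not killed by $N_a$, and let $z_a$ be its image under $N_a$. If all of them are killed, put $i(a)=\infty$. Choose a linear form $w$ which is positive on $C_\pi\setminus\{0\}$ and nonzero at each $z_a$. Replacing some $t_a$ by their inverses, we may assume that
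\begin{equation}\label{sign}
w(z_a)<0\quad\text{whenever }i(a)<\infty.
\end{equation}

We now find a return which turns in the directions of the chosen $t_a$. Take $y_a\in Q_a$ with $\xi_a(y_a)>0$, and put $x=\sum c_a$ and $y=\sum y_a$. There is an infinite path each of whose cylinders contains $x+\delta y$ for all small $\delta\geq0$. Lemma \ref{basic}(b) gives a return $g$ fixing $x$, and one of these cylinders $K$ with $gK\subset K$.

A power of $g$ preserves each $Q_a$ and hence fixes each $c_a$. By Lemma \ref{nofork}(c), after passing to a further power,
$$
g=t_1^{k_1}\cdots t_r^{k_r}.
$$
The $k_a$ are not all zero, since $g$ has infinite order. By Proposition \ref{product}, $K$ contains $c_a$ and $c_a+\delta y_a$. So $k_a\geq0$ by Lemma \ref{basic}(c).

Let $B=\{a:k_a>0\}$ and $N=\sum_{a\in B}k_aN_a$. Then $\tilde g=e^N$ maps the cylinder $\tilde K\subset C_\pi$ into itself. We show that $\tilde t_a$ is a transvection for every $a\in B$.

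First, $N_a$ vanishes on $V$ for all $a\in B$. Otherwise let $i=\min_{a\in B}i(a)\leq j$. By Lemma \ref{reduce}(a), there is $v\in\tilde K$ congruent modulo $V_{i-1}$ to $\lambda v_i$, with $\lambda>0$. Then
$$
Nv=\lambda\sum_{a\in B,\ i(a)=i}k_az_a\in V_{i-1},\qquad N^2v=0.
$$
Lemma \ref{basic}(c) gives $Nv\in C_\pi$, contradicting (\ref{sign}).

Second, let $a\in B$ and $a'\neq a$. Then $N_a$ maps the preimage of $Q_{a'}$ into $V$, and so induces a map $Q_{a'}\to V$. Let $s,s'$ be partners of class $a'$. Their lifts commute with $N_a$. The operator $(s-1)(s'-1)$ multiplies a center of $s$ by a nonzero scalar, while $(\tilde s-1)(\tilde s'-1)$ is nilpotent on $V$. So the induced map kills the centers of $s$, and likewise those of $s'$. Thus $N_a$ vanishes on the preimage of $Q_{a'}$.

Third, for $a\in B$ choose a lift $v\in\tilde K$ of $c_a$. By the first two points, $Nv=k_aN_a\tilde c_a\in V$ and $N^2v=0$. So $N_a\tilde c_a\in C_\pi$, and (\ref{sign}) forces $N_a\tilde c_a=0$.

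We have shown that $N_a$ vanishes on the preimage of $\R c_a+\sum_{a'\neq a}Q_{a'}$, which is a hyperplane containing $V$. So $\tilde t_a$ is a transvection fixing $V$ pointwise. \qed

\subsection{Proof of Proposition \ref{rigid}}
We work over $\Q$. Let $(t,t_1,t_2)$ be a fork in $\Lambda$, with $t=1+c\otimes\xi$ and $t_i=1+c_i\otimes\xi_i$. Let $\Theta\subset\tilde\Lambda$ be generated by the three lifts.

The matrix of values of the three axes on the three centers has rank two. Let $P$ be the span of the centers modulo its intersection with the kernels of the three axes. Then $P$ is a plane, and it is the only nontrivial composition factor of $\Theta$ on $\Q^d$. The image of $\Theta$ is Zariski dense in $SL(P)$, because $t$ and $t_1$ act as partners.

On the plane $P$, the commuting transvections $t_1,t_2$ are parallel. So there are nonzero integers $n_1,n_2$ such that
\begin{equation}\label{radical}
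\rho=t_1^{n_1}t_2^{n_2}=1+n_1c_1\otimes\xi_1+n_2c_2\otimes\xi_2
\end{equation}
is trivial on $P$. If $c_1,c_2$ are independent, then $\rho c\neq c$. Otherwise $\xi_1,\xi_2$ are independent and $\xi\rho\neq\xi$.

Let $U$ be the kernel of $\Theta\to SL(P)$. It is unitriangular in a suitable rational basis and contains $\tilde\rho$. By Malcev's theory \cite[Chapter II]{rag}, the span $\mathfrak u$ of $\log U$ is a Lie algebra of nilpotent matrices, and every element of $\mathfrak u$ has a nonzero multiple in $\log U$. By Levi's theorem, the Lie algebra of the Zariski closure of $\Theta$ contains a subalgebra $\mathfrak s$ mapping isomorphically onto $\mathfrak{sl}(P)$. It normalizes $\mathfrak u$. As an $\mathfrak s$-module, $\Q^d=P\oplus T$ with $T$ trivial.

We claim that $[\mathfrak s,\mathfrak u]\neq0$. Otherwise $\mathfrak u$ kills the summand $P$, by Schur's lemma and nilpotency. The subspace $Z$ of vectors fixed by $U$ is $\Theta$-invariant and contains $P$. Hence $\Theta$ acts unipotently on $\Q^d/Z$. The vector $c$ is an eigenvector of $(t-1)(t_1-1)$ with nonzero eigenvalue, so it lies in the image of $Z$ in $\Q^m$. This gives $\rho c=c$. The dual argument gives $\xi\rho=\xi$, a contradiction.

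So $\mathfrak u$ contains a nontrivial irreducible $\mathfrak s$-submodule of
$$
\operatorname{End}(P)\oplus\operatorname{Hom}(T,P)\oplus\operatorname{Hom}(P,T)\oplus\operatorname{End}(T).
$$
It is not $\mathfrak{sl}(P)$, since $\mathfrak u$ consists of nilpotent matrices. Hence it is a copy of $P$, and consists of the maps
$$
N_p=p\otimes\varphi+\psi\otimes\omega(p,\cdot),\qquad p\in P.
$$
Here $\omega$ is an area form on $P$, and $\varphi\in T^*$ and $\psi\in T$ are not both zero. Forms on one summand are extended by zero on the other.

Let $p,p'$ be a basis of $P$. If $\varphi=0$ or $\psi=0$, then $N_p$ and $N_{p'}$ are independent, have rank one, and satisfy $N_{p'}N_p=0$. Otherwise consider $[N_p,N_{p'}]\in\mathfrak u$. It acts on $P$ as a nonzero constant times $\varphi(\psi)$, so nilpotency gives $\varphi(\psi)=0$. Then
$$
[N_p,N_{p'}]=2\omega(p,p')\,\psi\otimes\varphi
$$
has rank one, and its image is killed by $N_p$, which has rank two. In both cases, exponentials of suitable multiples give $\tau$ and $u$. \qed

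\section{Proof of Theorem \ref{main}}

Let $H$ be the identity component of the Zariski closure of $\Gamma$. By hypothesis $H$ is irreducible on $\Q^d$. The remaining step is the following.

\begin{prop}\label{fork}
If $d\geq3$ and $\Gamma$ is strongly irreducible, then $\Gamma$ contains a fork.
\end{prop}

\subsection{Proof of Proposition \ref{fork}}
Suppose that $\Gamma=\Gamma_\pi$ has no fork, with $\pi$ as in Lemma \ref{reduce}. Let $t=1+c\otimes\xi\in\Gamma$ be a transvection. Neither $\xi(gc)$ nor $\xi(g^{-1}c)$ vanishes identically on $H$, so both are nonzero for some $g\in\Gamma$. Then $gtg^{-1}$ is a partner of $t$, and $t$ is active. There are finitely many classes, so the span of the centers of the class of $t$ is invariant under a subgroup of finite index. It is therefore $\R^d$. Lemma \ref{nofork}(c) becomes:

\begin{enumerate}
\item[$(*)$] If $g\in\Gamma$ preserves the line of centers or the fixed hyperplane of a transvection $t\in\Gamma$, then a positive power of $g$ is a power of $t$.
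\end{enumerate}

By $(*)$ and Proposition \ref{rigid}, $\Lambda$ has no fork. So Propositions \ref{product} and \ref{lift} apply, and some $\tilde t_a$ is a transvection. The other $\tilde t_{a'}$ commute with it, so they preserve its line of centers. This contradicts $(*)$ unless $r=1$. Hence $V$ has codimension two. Since $d\geq3$, we have $V\neq0$.

\smallskip
\emph{Every rational hyperplane containing $V$ is the fixed hyperplane of a transvection of $\Gamma$ with center outside $V$.}
Let $\ell$ be the corresponding line in $\R^d/V$. If $\ell$ meets the interior of the base cone of $\I'$, Lemma \ref{basic}(b) gives an element of $\Lambda\subset GL(2,\Z)$ of infinite order fixing $\ell$ pointwise. Its square is a transvection, whose lift is as required by Proposition \ref{lift}. Any other rational line is moved into that interior by a high power of one of these transvections.

\smallskip
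The orbit of $V$ under the closed paths at $\pi$ is infinite, since otherwise its $\Gamma$-orbit would be finite. Choose a closed path $\gamma$ such that $V'=M_\gamma V$ is not the span of a face of $C_\pi$. The statement just proved holds for $V'$ as well.

Consider the tiling of $C_\pi$ by the cylinders of the same level as $K_\gamma$. Choose $x\in M_\gamma F_j$ such that every facet hyperplane of $C_\pi$ or of a tile which passes through $x$ contains $V'$. Project $C_\pi$ and the tiles containing $x$ to the plane $\R^d/V'$. The images of the tiles tile the image of $C_\pi$. An image is pointed exactly when the cone has a face spanning $V'$. So the image of $C_\pi$ is a plane or a half-plane, and the image of $K_\gamma$ is pointed.

If the image of some tile is a half-plane, then the opposite half-plane is tiled by pointed images. If not, all the images of tiles are pointed. In either case there are a rational vector $v\neq0$ in $\R^d/V'$ and tiles $K_+$ and $K_-$ whose images are pointed and contain $v$ and $-v$, respectively. Let $t=1+c\otimes\xi\in\Gamma$ be a transvection fixing the preimage of $\R v$, normalized so that $c$ projects to $v$.

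Choose a full chain of faces of $K_+\cap V'$. It defines a node of the $(d-2)$-th link, which is a Markov algorithm in dimension two. Apply Lemma \ref{basic}(b) to $v$ in that link. We get a cylinder $K\subset K_+$ of $\I$ and a return $g\in\Gamma$ such that $gK\subset K$, $gV'=V'$ and $gv=v$. Then $g$ preserves $\ker\xi$ and has infinite order. By $(*)$, $t^kK\subset K$ for some $k\neq0$.

By Lemma \ref{basic}(c), $K_+$ contains $c$ or $-c$. Its image is pointed and contains $v$, so $c\in K_+$. In the same way $-c\in K_-$. Thus $C_\pi$ contains a line, a contradiction. \qed

\subsection{From a fork to arithmeticity}
We use three known results.

\begin{enumerate}
\item[(A)] \cite[Theorem 1.4]{katz}. A semisimple Lie subalgebra of $\mathfrak{gl}(d,\mathbb C)$ which acts irreducibly and is normalized by a unipotent matrix $t$ with $\operatorname{rank}(t-1)=1$ is $\mathfrak{sl}(d,\mathbb C)$ or the Lie algebra of a nondegenerate symplectic form.
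\item[(B)] \cite{ven}, in the form stated in \cite[Section 2]{gm}. Let $d\geq3$. Suppose that a Zariski dense subgroup of $SL(d,\Z)$ contains a transvection and a unipotent element which together generate $\Z^2$. Then it has finite index.
\item[(C)] \cite[Theorem 1.2]{sv}. Let $\Omega$ be a nondegenerate integral symplectic form. Suppose that a Zariski dense subgroup of $Sp(\Omega,\Z)$ contains three transvections whose centers span a three-dimensional space $W$ with $\Omega|_W\neq0$. Suppose also that their restrictions to $W$ generate a group containing a nontrivial element of the unipotent radical of the symplectic group of $W$. Then the subgroup has finite index.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
Let $d=2$. By Lemma \ref{basic}(b), every rational direction in the base cone is fixed by a parabolic element of $\Gamma$. The limit set therefore contains an arc, and so is the whole circle. A finitely generated Fuchsian group with full limit set is a lattice, so $\Gamma$ has finite index in $GL(2,\Z)$.

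Let $d\geq3$, and let $(t,t_1,t_2)$ be a fork in $\Gamma$, with $t=1+c\otimes\xi$. Its members are unipotent, so they lie in $H$. A complex $H$-invariant subspace either contains the orbit of $c$ or is killed by the orbit of $\xi$. By irreducibility over $\Q$ it is $\mathbb C^d$ or $0$. Thus $H\subset SL_d$ is absolutely irreducible, and hence semisimple. By (A), it is $SL_d$ or the group of a symplectic form $\Omega$.

In the first case, $t_1$ and $t_2$ generate $\Z^2$, and (B) applies to $\Gamma\cap H$.

In the second case, $\Omega$ is unique up to a scalar. So it may be taken integral, and $\Gamma$ preserves it up to sign. The axis of a symplectic transvection is determined by its center. Hence the centers $c_1,c_2$ of $t_1,t_2$ are independent, with $\Omega(c_1,c_2)=0$ and $\Omega(c,c_i)\neq0$. The span $W$ of $c,c_1,c_2$ therefore has dimension three. The element $\rho$ of (\ref{radical}) moves $c$, but acts trivially on the kernel of $\Omega|_W$ and on the quotient of $W$ by this kernel. So (C) applies to $\Gamma\cap H$.
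\end{proof}

Corollary \ref{tiling} is the case of a graph with one node.

\begin{proof}[Proof of Corollary \ref{cons}]
The first assertion is the congruence subgroup property \cite{bms}. The group $H(\R)$ is transitive on $\R^d\setminus\{0\}$ with noncompact stabilizers, so the lattice $\Gamma\cap H$ acts ergodically by Moore's theorem \cite{moo}.

Let $x$ not be a multiple of a rational vector. Its orbit under $H(\Z)$, for a standard integral structure on $H$, is dense \cite{dr}. So finitely many translates of $\overline{\Gamma x}$ cover $\R^d$. The interior of $\overline{\Gamma x}$ is then nonempty and invariant. By ergodicity it has full measure, and $\overline{\Gamma x}=\R^d$.
\end{proof}

\section{Examples}

\subsection{A test for irreducibility}
Suppose that the matrix $M$ of some closed path has an irreducible characteristic polynomial, and an eigenvalue $\theta$ strictly larger in modulus than the others. Then no other conjugate of $\theta$ has the same $k$-th power, so every $M^k$ has an irreducible characteristic polynomial. Hence $\Gamma$ is strongly irreducible.

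For instance, Selmer's algorithm on the cone $x_1\leq\dots\leq x_d\leq x_1+x_2$, with $d\geq3$, is a Markov algorithm with one node and two arrows \cite[Section 5]{cn}. One arrow carries the companion matrix of $X^d-X-1$, which passes the test by \cite{sel}. Its spectrum is not invariant under $z\mapsto1/z$ or under $z\mapsto-1/z$. So the first case of Theorem \ref{main} holds.

\subsection{Rauzy induction}
Consider a Rauzy class whose intersection form $\Omega_\pi$ is nondegenerate. Up to transposition, $\Gamma$ is its Rauzy--Veech group. That group preserves $\Omega_\pi$ and contains the symplectic transvections along the basis vectors \cite[Section 2]{gr}. Since the permutation is irreducible, the graph of pairs of basis vectors with nonzero intersection is connected. So a nonzero subspace invariant under powers of these transvections contains one basis vector, and then all of them.

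The second case of Theorem \ref{main} therefore holds. This recovers the finite index statement of \cite{amy,gr} for the minimal strata, to which the general case is reduced in \cite{gr}. It does not use the classification of the components of strata.

\subsection{Limits of the result}
The absence of gaps is essential. High powers of two generic positive matrices of $SL(d,\Z)$, $d\geq3$, map $\R^d_+$ onto subcones with disjoint interiors and generate a Zariski dense free group, which is thin.

Strong irreducibility cannot be dropped from Theorem \ref{main} as stated. The product of two Euclidean algorithms is a connected nontrivial algorithm in dimension four, with monodromy contained in $SL(2,\Z)\times SL(2,\Z)$. For reducible monodromy we have proved only Theorem \ref{trans}, and we do not know whether the image of $\Gamma$ on each composition factor is always arithmetic. The proof also gives no bound for the index in Theorem \ref{main}.

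\end{document}
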